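\documentclass[11pt]{amsart}
\usepackage{amssymb}

\numberwithin{subsection}{section}
\numberwithin{equation}{subsection}

\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\newcommand\cB{\mathcal{B}}
\newcommand\cG{\mathcal{G}}
\newcommand\cH{\mathcal{H}}
\newcommand\cL{\mathcal{L}}
\newcommand\cM{\mathcal{M}}
\newcommand\cO{\mathcal{O}}
\newcommand\cQ{\mathcal{Q}}
\newcommand\cT{\mathcal{T}}
\newcommand\cX{\mathcal{X}}
\newcommand\ocM{\overline{\mathcal{M}}}
\newcommand\FF{\mathbb{F}}
\newcommand\GG{\mathbb{G}}
\newcommand\PP{\mathbb{P}}
\newcommand\QQ{\mathbb{Q}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\Spec{\operatorname{Spec}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\End{\operatorname{End}}
\newcommand\val{\operatorname{val}}

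\begin{document}

\title[Moduli of Galois covers with arbitrary group]{Moduli of Galois covers with arbitrary group in mixed characteristics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $G$ be any finite group. We construct a complete moduli stack over $\ZZ$ of $G$-covers $Y\to\cX$. Here $Y$ is a stable curve, $\cX$ is a twisted curve as in \cite{AOV2}, the map is finite and flat, and every subquotient of $G$ of prime order gives a torsor under a finite flat group scheme. For $G=\ZZ/p\ZZ$ this is the stack $ST_{p,g,h,n}$ of Abramovich and Romagny \cite{AR}. After inverting $|G|$ it is the stack of twisted $G$-covers of \cite{ACV}.

Abramovich \cite{Ab} described the reduction of a single cover when the Sylow $p$-subgroup is normal of order $p$, and asked what happens for other groups. The complete spaces of \cite{AOV2} require a linearly reductive group scheme and give up the stability of $Y$. Those of \cite{AO,Ma} come from spaces of maps between nodal curves, which need not be flat. More recently Hippold \cite{Hi} studied logarithmic spaces of covers of degree $p$, and Temkin \cite{Te} treated $(\ZZ/p\ZZ)^2$ acting by translations in genus one.

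The obstacle to extending \cite{AR} is that the reduction of a $G$-torsor is usually not a torsor under any group scheme; see the examples in \cite{Ab,To} and Proposition~\ref{nogroup}. However, the Katz--Mazur condition which \cite{AR} imposes on the group scheme makes sense for the groupoid $Y\times_\cX Y$, and it determines the twisted curve $\cX$. Group schemes can then be added one prime-order layer at a time.

\subsection{Rigidified covers}
Sections $z_1,\dots,z_m$ of a finite locally free scheme of rank $m$ form a \emph{full set of sections} if, after every base change, the norm of every function $\phi$ equals $\prod\phi(z_i)$; see \cite[\S1.8]{KM}. Let $C$ be a group of prime order $p$ and $\cG$ a finite locally free group scheme of order $p$. As in \cite{AR}, a homomorphism $C\to\cG$ is a \emph{generator} if it gives a full set of sections, and $\cG$ is then \emph{rigidified}.

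\begin{definition}
Let $H$ be a finite group. An \emph{$H$-cover} is a finite locally free morphism $Y\to\cX$ of degree $|H|$, with an action of $H$ on $Y$ over $\cX$ whose graphs $\Gamma_\sigma$ form a full set of sections of the first projection $Y\times_\cX Y\to Y$.

Suppose that $H$ acts on a nodal curve $Y$ with an \'etale marking divisor $P$ in its smooth locus. A \emph{twisted quotient} of $Y$ by $H$ is an $H$-cover $Y\to\cX$ for this action, where $\cX$ is a twisted curve with unordered markings, and the scheme-theoretic preimage of these markings is $P$.
\end{definition}

A torsor under a rigidified group scheme is a $C$-cover. A Galois cover of smooth curves over a field is an $H$-cover, however wild its ramification. The action need not be faithful: the Frobenius map of a smooth curve in characteristic $p$ is a $\ZZ/p\ZZ$-cover for the trivial action.

\subsection{Stable $G$-torsors}
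Let $g,h,n$ be nonnegative integers.

\begin{definition}\label{def}
A \emph{stable $G$-torsor} of type $(g,h,n)$ over a scheme $S$ consists of the following.
\begin{enumerate}
\item A stable curve $(Y,\{P_i\}_{i=1}^n)$ of genus $g$ with disjoint \'etale marking divisors, and an action of $G$ for which every geometric fiber of every $P_i$ is an orbit.
\item For each subgroup $H\subset G$, a twisted quotient $f_H:Y\to\cX_H$, such that $f_H$ factors through $f_N$ whenever $N\subset H$. The curve $\cX=\cX_G$ has genus $h$.
\item For each $H$ and each normal subgroup $N\subset H$ of prime index, a group scheme $\cG_{H/N}$ over $\cX_H$ with a generator $H/N\to\cG_{H/N}$, and a structure of $\cG_{H/N}$-torsor on
$$Z_{H/N}=\Spec_{\cX_H}\big((\cX_N\to\cX_H)_*\cO_{\cX_N}\big)$$
for which $Y\to Z_{H/N}$ is $H$-equivariant.
\end{enumerate}
We require that each $\sigma\in G$ transport the data attached to $N\subset H$ to those attached to $\sigma N\sigma^{-1}\subset\sigma H\sigma^{-1}$, up to isomorphism.
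\end{definition}

One has $Z_{H/N}=\cX_N$ outside characteristic $2$, and also on every fiber that is a limit from characteristic $0$ (Proposition~\ref{tower}). For solvable $G$ the map $Y\to\cX$ is then a composite of torsors. Stable $G$-torsors and their cartesian diagrams form a fibered category $ST_{G,g,h,n}$ over $\Spec\ZZ$. The principal result of the paper is the following.

\begin{theorem}\label{main}
For every finite group $G$, the category $ST_{G,g,h,n}$ is a proper Deligne--Mumford stack over $\ZZ$ with finite diagonal. It is finite over the stack of stable marked curves, so its coarse moduli space is projective. Over $\ZZ[1/|G|]$ it is the stack of $G$-torsors $Y\to\cX$ over twisted curves, with $Y$ a stable marked curve, of \cite{ACV}.
\end{theorem}

For $G=\ZZ/p\ZZ$ the first assertion is the main theorem of \cite{AR}. The second strengthens it in that case too.

\subsection{The closure of the generic fiber}
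Abramovich and Romagny ask for the closure of the locus of \'etale covers in $ST_{p,g,h,n}$. To state the answer we use \cite[Appendix A]{AR} and Cartier duality. Over $\ZZ_p$, rigidified group schemes of order $p$ correspond to triples $(L,u,b)$, where $L$ is a line bundle, $u\in\Gamma(L)$, $b\in\Gamma(L^{1-p})$ and $u^{p-1}b=p$. Locally the dual Hopf algebra is generated by an element $D$ with
$$D^p+b\sum_{i=1}^{p-1}\frac1p\binom pi u^{i-1}D^i=0,$$
and the generator is the group-like element $1+uD$. Where $u$ is invertible the group is $\ZZ/p\ZZ$. Where $u=0$ it has height one, Lie algebra $L$, and $D^p=-bD$.

\begin{theorem}\label{closure}
Let $(\cX,\cG,Y)$ be a stable $p$-torsor over an algebraically closed field of characteristic $p$, with triple $(L,u,b)$. It lies in the closure of the \'etale locus if and only if it lifts to characteristic $0$. This happens if and only if every component $\cX_v$ of the normalization of $\cX$ can be given a number $\rho_v\in[0,1]\cap\QQ$ and a rational section $\theta_v$ of $L|_{\cX_v}$, invertible away from the nodes, such that:
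\begin{enumerate}
\item $u|_{\cX_v}=\theta_v$ if $\rho_v=0$, and $u|_{\cX_v}=0$ otherwise;
\item $b|_{\cX_v}=\theta_v^{1-p}$ if $\rho_v=1$, and $b|_{\cX_v}=0$ otherwise;
\item at a node joining $\cX_v$ to $\cX_{v'}$, the sections $\theta_v,\theta_{v'}$ have opposite orders $j,-j$ in the coordinates of the twisted curve; the sign of $j$ is that of $\rho_{v'}-\rho_v$, zero included; and the two values agree if $j=0$.
\end{enumerate}
\end{theorem}

In particular $ST_{p,g,h,n}$ need not be flat over $\ZZ$ (see \ref{notflat}). These conditions are the counterpart, for the stack of \cite{AR}, of the degeneration data in the degree $p$ lifting theorems of \cite{He,Ma,BT,Hi}. Our proof is by logarithmic deformation theory; compare \cite{We} for a group scheme defined over the base.

For general $G$ we do not have a modular description of the closure. We can, however, dominate it by a toroidal stack when $h\le1$. Let $\cH_{G,g,h,n}\subset ST_{G,g,h,n}\otimes\QQ$ be the Hurwitz stack, where $Y$ is smooth. Let $\cO$ be the local ring of a number field $K$ at a prime above $p$, with its standard log structure. A \emph{log smooth model} over $\cO$ is a proper, log smooth, fine and saturated Deligne--Mumford log stack $\cM/\cO$ whose locus of trivial log structure is $\cH_{G,g,h,n}\otimes K$, and over which the universal stable $G$-torsor extends.

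\begin{theorem}\label{models}
Let $G$ be a finite group and $p$ a prime.
\begin{enumerate}
\item If $h\le1$, then $\cH_{G,g,h,n}$ has a log smooth model over some such $\cO$.
\item If $p^2$ divides $|G|$, there are $g$ and $n$ for which $\cH_{G,g,0,n}$ has no log smooth model over any $\cO$ that is tamely ramified over $\ZZ_{(p)}$.
\end{enumerate}
\end{theorem}

Part (1) uses de Jong's method of fibering in curves \cite{dJ}. We do not know whether it holds for $h\ge2$.

\subsection{Organization}
Section~\ref{Sec:stack} proves uniqueness of twisted quotients and algebraicity. Section~\ref{Sec:proper} checks the valuative criterion and deduces Theorem~\ref{main}. Theorems~\ref{closure} and~\ref{models} are proved in Sections~\ref{Sec:closure} and~\ref{Sec:models}. Section~\ref{Sec:examples} contains examples.

\section{The stack $ST_{G,g,h,n}$}\label{Sec:stack}

Let $S$ be a noetherian scheme and $Y\to S$ a projective nodal curve with connected fibers. Let $P$ be an \'etale marking divisor, and let $G$ act on $(Y,P)$. Stability will not be needed until \ref{pfmain}. Denote by $\cQ_H$ the fibered category over $S$ of twisted quotients of $Y$ by $H$. Denote by $\cT$ that of the conjugation-invariant data (2) and (3) of Definition~\ref{def}, with no condition on the genus. This section proves:

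\begin{proposition}\label{alg}
Each $\cQ_H\to S$ is a monomorphism of finite type, and $\cT$ is affine and of finite type over the fiber product of the $\cQ_H$.
\end{proposition}

Let $Y^\circ\subset Y$ be the complement of the nodes and markings. It is dense in every fiber, and the fibers are reduced. So its preimage in any flat $Y$-scheme is schematically dense, also after base change. We refer to this fact as \emph{density}. A node of a geometric fiber is \emph{inverted} by $H$ if some element of $H$ fixes it and exchanges its branches.

\subsection{Local structure of twisted quotients}
Let $\GG_m$ act with weights $1,-1$ on $T=\Spec\cO_S[\xi,\eta]/(\xi\eta-\tau)$, or with weight $1$ on $T=\Spec\cO_S[\xi]$. Near a node or marking of index $r$, and \'etale locally on its coarse space, a twisted curve has a representable \'etale map to $[T/\mu_r]$. In what follows the second coordinate is to be ignored at a marking.

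\begin{lemma}\label{local}
Let $Y\to\cX$ be a twisted quotient by $H$, with coarse curve $X$. Let $y$ be a geometric point of $Y$, with image $x$ and stabilizer $H_y$ of order $d$.
\begin{enumerate}
\item The geometric fibers of $Y\to X$ are the orbits of $H$, and the local degree of $Y\to\cX$ at $y$ is $d$.
\item The point $x$ is a node if and only if $y$ is a node not inverted by $H$.
\item If $x$ is a node or marking, its index is $d$. Near $y$ there are an \'etale map $(s,t):Y\to T$ and a unit $\epsilon$ such that $Y\to[T/\mu_d]$ is given by the $\mu_d$-torsor $w^d=\epsilon$ and the functions $\xi=sw$, $\eta=t/w$.
\end{enumerate}
\end{lemma}

\begin{proof}
Over an algebraically closed field, a full set of sections passes through each point of a finite scheme as many times as the length at that point. To see this, take the norm of $1+ae$, with $e$ an idempotent and $a$ an indeterminate. Applied to $Y\times_\cX\{y\}$, this gives (1).

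Let $x$ be a node of index $r$. The induced $\mu_r$-torsor on $Y$ is locally $w^r=\epsilon$. By equivariance $\xi=sw$ and $\eta=t/w$, where $s,t$ vanish at $y$ and $st=\tau$. On the geometric fiber, flatness shows that the annihilator of $s$ is $(t)$ and the annihilator of $t$ is $(s)$. Hence $y$ is a node, and $s,t$ generate the ideals of its two branches. So $(s,t)$ is \'etale. The fiber over $\xi=\eta=0$ is $\{w^r=\epsilon(y)\}$, so $r=d$. At a marking, $s$ is an equation of $P$, and the same conclusions follow. This proves (3).

If $x$ is a node, the branches at $y$ lie over different branches of $X$, so they are not exchanged. If $y$ is a node and $x$ is smooth, they lie over the same branch, so they are exchanged by (1).
\end{proof}

\begin{lemma}\label{unique}
Over any base, a twisted quotient of $Y$ by $H$ is unique up to a unique isomorphism.
\end{lemma}

\begin{proof}
Put $E_H=Y\times_\cX Y$. Then $\cX=[Y/E_H]$, and the markings of $\cX$ descend from $P$. So it is enough to recover the groupoid $E_H$ from the action.

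We use \cite[Theorem 1.10.1]{KM}: a finite locally free closed subscheme of a smooth curve, with a full set of sections, is the sum of these sections as a Cartier divisor. Over $Y^\circ$ the stack $\cX$ is an algebraic space, so
$$E_H|_{Y^\circ}=\sum_{\sigma\in H}\Gamma_\sigma\ \subset\ Y^\circ\times_SY^\circ .$$
This identifies the groupoids of any two twisted quotients over $Y^\circ$. By density the identification has at most one extension, and an extension respects the groupoid structures. We may therefore construct it \'etale locally on $Y/H$, which has the same \'etale site as $X$. So we replace $Y$ by a neighbourhood of a node or marking $y$, and $H$ by $H_y$.

If $y$ is an inverted node, then $E_H=Y\times_XY$. By descent and density, $\cO_X$ consists of the functions on $Y$ whose two pullbacks to $E_H|_{Y^\circ}$ agree. So $E_H$ is determined by the action.

Otherwise take $s,t$ as in Lemma~\ref{local}, and put
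$$W=Y\times_{[T/\GG_m]}Y=\{(y_1,y_2,z):\ s(y_2)=z\,s(y_1),\ t(y_2)=z^{-1}t(y_1)\},$$
where $z\in\GG_m$. This is a smooth curve over $Y$. The map $\cX\to[T/\GG_m]$ is representable and separated, so $E_H$ is a closed subscheme of $W$. The section $\Gamma_\sigma$ of $W$ is given by a unit $z_\sigma$ with
\begin{equation}\label{balanced}
\sigma^*s=z_\sigma s,\qquad \sigma^*t=z_\sigma^{-1}t,
\end{equation}
and such a unit is unique by density. The theorem of Katz and Mazur gives
\begin{equation}\label{sum}
E_H=\sum_{\sigma\in H}\Gamma_\sigma\ \subset\ W.
\end{equation}
Finally $W$ depends only on $(Y,P)$. Indeed, up to order, any other coordinates at a node are $as,a't$, with $a,a'$ units and $aa'\in\cO_S^\times$ \cite[\S2]{FK}. At a marking any other coordinate is $as$. In both cases $z\mapsto z\,a(y_2)/a(y_1)$ identifies the two versions of $W$.
\end{proof}

\begin{lemma}\label{intermediate}
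Let $N\subset H$, and suppose that both twisted quotients exist.
\begin{enumerate}
\item A factorization $\pi:\cX_N\to\cX_H$ of $f_H$ is the same as a morphism $E_N\to E_H$ over $Y\times_SY$. There is at most one.
\item Suppose that $\pi$ exists and that $N$ is normal of prime index $p$. Then $Z_{H/N}\to\cX_H$ is finite locally free of degree $p$, and its formation commutes with base change. The map $\cX_N\to Z_{H/N}$ is an isomorphism away from the images of the nodes inverted by $H$ but not by $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
By density a morphism $E_N\to E_H$ is unique and is a morphism of groupoids. This gives (1).

Away from the nodes inverted by $H$, the descriptions of $E_N$ and $E_H$ as sums of sections show that $E_N\to E_H$ is a closed immersion. There $\pi$ is representable, hence finite. It is flat of degree $p$, because $f_N$ and $f_H$ are finite locally free. At a node inverted by $N$ neither curve is twisted, so $\pi$ is again finite.

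Since $\cX_N$ is tame, $\pi_*\cO$ is flat over $S$ and commutes with base change \cite[Corollary 3.3]{AOV1}. So local freeness can be checked on geometric fibers. At the image of an inverted node, $\pi_*\cO$ is a torsion-free sheaf on a smooth curve, hence locally free.
\end{proof}

\subsection{Proof of Proposition~\ref{alg}}\label{pfalg}
We use two standard facts about a proper flat $S$-scheme. The sections of a vector bundle on it are represented by an affine $S$-scheme of finite type. The condition that a given closed subscheme be the whole scheme is closed on $S$ \cite[Appendix B]{AR}. Both pass by descent to a twisted curve with a finite flat cover by $Y$.

{\sc The quotients.} Here we follow \cite[\S2]{AR}. \'Etale locally on $S$ we may order the $H$-orbits in $P$. By Lemma~\ref{local} the indices of a twisted quotient divide $|H|$, and its topological type is bounded in terms of $Y$. Such twisted curves form an algebraic stack of finite type \cite[Corollary A.8]{AOV2}. So do the pairs consisting of such a curve and a finite flat map $f$ of degree $|H|$ from $Y$, by the theory of the Hilbert scheme and \cite[Corollary C.4]{AOV2}.

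The actions of $H$ on the algebra $f_*\cO_Y$ form an affine scheme of finite type over this stack. The remaining requirements are closed: the action is the given one, $P$ is the preimage of the markings, and the graphs form a full set of sections \cite[\S1.9]{KM}. So $\cQ_H$ is algebraic of finite type. By Lemma~\ref{unique} it is a subfunctor of $S$.

{\sc The factorizations.} By Lemma~\ref{intermediate} these are homomorphisms $\cO_{E_H}\to\cO_{E_N}$ of vector bundles on $Y$, subject to closed conditions.

{\sc The torsors.} Write $Z=Z_{H/N}$. A torsor structure gives a map $\mu:Z^3\to Z$ over $\cX_H$: the point $\mu(a,b,c)$ is the image of $c$ under the group element taking $b$ to $a$. It satisfies
$$\mu(a,a,c)=c,\quad \mu(a,b,b)=a,\quad \mu(\mu(a,b,c),d,e)=\mu(a,b,\mu(c,d,e)).$$
Conversely, given such a $\mu$, the automorphisms that are fppf locally of the form $\mu(a,b,-)$ make up a group sheaf under which $Z$ is a torsor. By descent it is a finite locally free group scheme.

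So datum (3) consists of $\mu$ and an action of $H/N$ on $Z$. Both are given by sections of vector bundles on $\cX_H$. The identities above, the identity $\sigma c=\mu(\sigma a,a,c)$, the generator condition and the equivariance of $Y\to Z$ are closed conditions.

The data (2) and (3) are thus represented by a separated $S$-scheme on which $G$ acts by transport. Its fixed subscheme is $\cT$. \qed

\section{Properness}\label{Sec:proper}

We keep the notation of the previous section.

\begin{proposition}\label{finite}
Each $\cQ_H$ is a closed subscheme of $S$, and $\cT$ is finite over $S$.
\end{proposition}

\begin{proof}
By Proposition~\ref{alg} only the existence part of the valuative criterion is needed. Let $S=\Spec R$, where $R$ is a complete discrete valuation ring with fraction field $K$ and algebraically closed residue field. We may extend $K$. So we assume that the markings, nodes and branches of $Y_K$ are rational, and that its components are geometrically irreducible. Let $Y_K\to\cX_K$ be a twisted quotient by $H$.

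{\sc The coarse curve.} The normalization of $Y$ is a disjoint union of nodal curves $Y_v/R$ with smooth generic fibers. The markings and the branches of the nodes of $Y_K$ give disjoint sections of its smooth locus. Let $D\subset H$ be the stabilizer of $Y_v$, and let $q$ be the order of the subgroup acting trivially on $Y_v$.

By Lemma~\ref{local}(1), the map from $Y_{v,K}/D$ to the normalization of its image in $X_K$ is purely inseparable of degree $q$. So it is the $q$-th power relative Frobenius, or the identity if $q=1$. The quotient $Y_v/D$ is a nodal curve over $R$, and smooth points map to smooth points \cite[Appendice]{Ra1}. Take the Frobenius twists $(Y_v/D)^{(q)}$, one for each orbit of components, and glue them along the pairs of sections that correspond to the nodes of $X_K$. We obtain a nodal curve $X/R$ extending $X_K$, and a finite map $Y\to X$ whose geometric fibers are the orbits.

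Over the smooth locus of $X$ this map is flat of degree $|H|$, since $Y$ is Cohen--Macaulay. Hence at a closed point $y$ it has degree $d=|H_y|$ over each branch of the special fiber of $X$.

{\sc Twisting at the markings.} Near a marked point $y$, the marking of $X$ pulls back to $dP$. This gives a lift to the stack of $d$-th roots of the marking, and $H$ acts over that stack. The lift is flat, being finite from a Cohen--Macaulay scheme to a regular stack of the same dimension.

{\sc Twisting at the nodes.} We use the construction of \cite[\S3.2]{Ab}. Let $x_1x_2=c$ be a node of $X$. Choose a point $y$ above it, with equation $st=\tau$. The other points above the node are treated by transport under $H$.

We claim that, after ordering $s,t$ suitably and scaling $x_2$ by a unit of $R$,
$$x_1=\epsilon s^d,\qquad x_2=\epsilon^{-1}t^d$$
for a unit $\epsilon$, and that units $z_\sigma$ satisfying \eqref{balanced} exist for all $\sigma\in H_y$. If $\tau\ne0$, then $Y$ is normal at $y$ and the functions $x_1,x_2,\sigma^*s$ have vertical divisors. Both claims follow by comparing these divisors with those of $s$ and $t$.

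If $\tau=0$, then $x_1=\epsilon_1s^d$ on one branch and $x_2=\epsilon_2t^d$ on the other. Scale $x_2$ so that $\epsilon_1\epsilon_2=1$ along the singular section. Then $\epsilon_1$ and $\epsilon_2^{-1}$ glue to $\epsilon$. Similarly $\sigma^*s/s$ and $t/\sigma^*t$ are units on the two branches. They agree along the section because \eqref{balanced} holds over $K$, so they glue to $z_\sigma$.

Now twist $X$ by the chart $\xi^d=x_1$, $\eta^d=x_2$, $\xi\eta=\tau$, and lift $Y\to X$ by $w^d=\epsilon$, $\xi=sw$, $\eta=t/w$. Over the chart, which is reduced, the lift has rank $d$ at the generic points and at the origin. So it is flat. The substitution $w\mapsto w/z_\sigma$ extends $\sigma^*$ and fixes $\xi$ and $\eta$. So $H_y$ acts over the twisted curve, and these local actions glue by density.

We have built a finite locally free map $Y\to\cX$ with an action of $H$. The graphs form a full set of sections over a closed subscheme of $Y$ containing $Y_K^\circ$, hence over $Y$. This proves the assertion about $\cQ_H$.

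{\sc Extension of the factorizations.} Start now from a point of $\cT(K)$. All its twisted quotients extend. For $N\subset H$, the homomorphism $\cO_{E_H}\to\cO_{E_N}$ is given over $Y_K$. Over $Y^\circ$ it exists as the inclusion of one sum of graphs in another. The remaining points have codimension $2$ in the Cohen--Macaulay scheme $Y$, so the homomorphism extends.

{\sc Extension of the torsors.} Let $N$ be normal in $H$ of prime index $p$. We must extend $\mu$ and the action of $H/N$ on $Z=Z_{H/N}$; the closed conditions of \ref{pfalg} will then persist. Again it is enough to do so at each generic point of the special fiber of $\cX_H$. We use Raynaud's argument \cite[Proposition 1.2.1]{Ra2}; see also \cite{Ro}.

Let $A$ be the local ring at such a point, and $\Spec B$ its preimage in $Z$. Then $A$ is a discrete valuation ring, and $B$ has reduced special fiber. So $B$ is integrally closed in its generic fiber, and $H/N$ acts on it. This action is transitive on the closed points.

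Let $\cG$ be the closure of the generic group scheme in $\Aut_AB$. It is a flat subgroup scheme. The generator meets every point of the generic fiber, so $\cG$ is set-theoretically the union of the sections given by $H/N$. Hence $\cG$ is finite, of order $p$.

The stabilizer of a closed point of $\Spec B$ has order $1$ or $p$, and the order is the same at all closed points. If it were $p$, the special fiber of $\cG$ would act trivially on the reduced special fiber of $\Spec B$. This is impossible because $\cG\subset\Aut_AB$. So the action is free. Comparing ranks, $\Spec B$ is a $\cG$-torsor, and $\mu$ extends.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{pfmain}
Let $\ocM$ be the stack of stable curves of genus $g$ with $n$ \'etale marking divisors of degree at most $|G|$. It is a proper Deligne--Mumford stack with finite diagonal and projective coarse space \cite{DM,Kn}. The stack of such curves with a $G$-action is closed in a fiber power of the inertia stack, so it is finite over $\ocM$. The conditions that the $P_i$ be orbits and that $\cX$ have genus $h$ are open and closed. By Proposition~\ref{finite}, $ST_{G,g,h,n}\to\ocM$ is representable and finite. The first two assertions follow.

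Next, \emph{a stable $G$-torsor can have an inverted node only in characteristic $2$}. Suppose that $\sigma$ inverts $y$, and take $H=\langle\sigma\rangle$ and $N=\langle\sigma^2\rangle$. The image of $y$ in $\cX_H$ is untwisted and has a single preimage in $Z_{H/N}$. So the group scheme $\cG_{H/N}$ of order $2$ is not \'etale.

Now invert $|G|$. There are no inverted nodes, and every generator is an isomorphism. So $Y\to\cX_C$ is an \'etale $C$-torsor for every $C$ of prime order. It follows that $G$ acts freely on $Y^\circ$. By \eqref{sum} it also follows that, at a node or marking $y$, the character $\sigma\mapsto z_\sigma(y)$ of $G_y$ is injective. The graphs in $E_G$ are therefore disjoint, and $Y\to\cX$ is a $G$-torsor. Conversely a $G$-torsor carries exactly one set of data (2) and (3), given by $\cX_H=[Y/H]$ and $\cG_{H/N}=H/N$. \qed

\begin{proposition}\label{tower}
Consider a geometric point of $ST_{G,g,h,n}$ that has characteristic other than $2$, or lies in the closure of the generic fiber. Then no node is inverted, and $Z_{H/N}=\cX_N$ for all $N$ and $H$.
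\end{proposition}

\begin{proof}
By Lemma~\ref{intermediate} it is enough to exclude inverted nodes, and the first case was treated above. Smooth curves are dense in the generic fiber \cite{ACV}. So in the second case there is a family over a complete discrete valuation ring, with the given special fiber and a smooth generic fiber of characteristic $0$.

Suppose that $\sigma$ inverts a node $st=\tau$. The function $\sigma^*s-s$ vanishes at the node but on neither branch. In the completed local scheme it therefore cuts out a nonempty horizontal divisor. At the generic points of this divisor we also have $\sigma^*t=t$. These points are unmarked and fixed by $\sigma$, which is impossible in characteristic $0$.
\end{proof}

\section{The closure of the \'etale locus in degree $p$}\label{Sec:closure}

We prove Theorem~\ref{closure}. Let $k$ be the ground field.

\subsection{The conditions imply liftability}\label{suff}
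Choose a sufficiently divisible integer $e>0$. Put $R=W(k)[\pi]/(\pi^{(p-1)e}-p)$ and $S_m=\Spec R/(\pi^{m+1})$, with the log structure generated by $\pi$. If $\alpha:M\to\cO$ is a log structure and $\lambda$ a section of $\overline M$, let $\cO(-\lambda)$ be the line bundle whose local generators are the lifts of $\lambda$ to $M$.

{\sc A classifying stack.} Let $\cL_m$ be the algebraic stack over $S_m$ classifying a fine saturated log structure $M$ over that of $S_m$, together with a section $\lambda$ of $\overline M$ such that $e\bar\pi-\lambda\in\overline M$. It is \'etale over Olsson's stack of log structures. So the classifying map to $\cL_m$ is smooth exactly when the log structure is log smooth over $S_m$ \cite{Ol1}.

For a local lift $a$ of $\lambda$, the formulas
$$L=\cO(\lambda),\qquad u=\alpha(a),\qquad b=\alpha(\pi^e/a)^{p-1}$$
define a triple on $\cL_m$, hence a rigidified group scheme. Let $\cB_m\to\cL_m$ be its classifying stack.

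{\sc A log structure on $\cX$.} Put $\lambda_v=e\rho_v\in\ZZ$. At a node as in condition (3), put $\ell=(\lambda_{v'}-\lambda_v)/j$ if $j\neq0$, and $\ell=1$ if $j=0$. This is a positive integer. Choose also a constant $c\in k^\times$ for each node. The canonical log structure of $\cX$ \cite[Appendix A]{AOV2} then induces a log smooth structure over $S_0$, with relation $\xi\eta=c\pi^\ell$ at the node. Here $\xi$ is the coordinate on $\cX_v$.

Let $\lambda$ be the section of $\overline M_\cX$ equal to $\lambda_v\bar\pi$ on $\cX_v$ away from the nodes, and to $\lambda_v\bar\pi+j\bar\xi$ at the node. It defines a map $\cX\to\cL_0$.

The dual of $\pi^{\lambda_v}$ is a rational section of $\cO(\lambda)|_{\cX_v}$ with the same divisor as $\theta_v$. Matching the two gives an isomorphism $\cO(\lambda)|_{\cX_v}\simeq L|_{\cX_v}$. These isomorphisms agree at the nodes with $j=0$, by (3). At any other node they differ by a scalar. Since $\pi^{\lambda_v}\xi^j=c^j\pi^{\lambda_{v'}}\eta^{-j}$, we can choose $c$ so that this scalar is $1$. Then $\cO(\lambda)\simeq L$, and conditions (1) and (2) say that the isomorphism respects $u$ and $b$. Thus $\cG$ is pulled back from $\cL_0$, and the torsor $Y$ defines a map $\cX\to\cB_0$.

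{\sc Smoothness.} Near a smooth point of $\cX$ the section $u$ is invertible or identically zero. So there $Y\to\cX$ is \'etale or a universal homeomorphism. In both cases the nodal curve $Y$ is unibranch, hence smooth. Together with Lemma~\ref{local}(3), this shows that the log structure pulled back to $Y$ is log smooth over $S_0$. So $Y\to\cL_0$ is smooth and representable. It is the base change of $\cX\to\cB_0$ along the flat cover $\cL_0\to\cB_0$. Hence $\cX\to\cB_0$ is smooth and representable.

{\sc Deformation.} The obstruction to lifting a smooth representable morphism along a square-zero thickening of its target lies in $H^2$ of a quasi-coherent sheaf on the source \cite[Theorem 1.4]{Ol2}. Here this group vanishes, since the source is tame with one-dimensional coarse space. We obtain compatible smooth liftings $\cX_m\to\cB_m$ for all $m$.

Each $\cX_m$ is log smooth and integral over $S_m$, hence flat. It is a twisted curve. Indeed, near a node or marking the log structure gives a map to $[T/\GG_m]$. A factorization through $[T/\mu_d]$ is a trivialization of the $d$-th power of the tautological line bundle. By tameness such a trivialization lifts from $\cX$, locally on the coarse space. The lifted chart is \'etale by flatness.

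The torsors $Y_m\to\cX_m$ are therefore compatible points of $ST_{p,g,h,n}(S_m)$. As this is a Deligne--Mumford stack of finite type, they come from an $R$-point. Its generic fiber has characteristic $0$, so it lies in the \'etale locus.

\subsection{The conditions hold on the closure}
An \'etale torsor in characteristic $p$ satisfies the conditions with $\rho_v=0$ and $\theta_v=u$. By \ref{suff}, a point in the closure of the \'etale locus is therefore a specialization of a smooth cover in characteristic $0$. For fixed $\rho_v$ and fixed orders at the nodes, the possible $\theta_v$ form a $k$-scheme of finite type. So we may enlarge $k$, and assume that our torsor is the special fiber of a generically smooth one over a complete discrete valuation ring $R$ of mixed characteristic. We may also assume $p=\varpi^{p-1}$ with $\varpi\in R$.

Since $u^{p-1}b=p$, the divisor of $u$ is vertical. The special fiber is reduced, so there is $a_v\in R$ such that $u/a_v$ is invertible at the generic point of $\cX_v$. Put $\rho_v=\val(a_v)/\val(\varpi)\in[0,1]$. Choose $a_v$ to depend only on $\rho_v$, with $a_v=1$ for $\rho_v=0$ and $a_v=\varpi$ for $\rho_v=1$. Let $\theta_v$ be the restriction of $u/a_v$.

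Condition (1) is clear, and (2) follows from $b=(\varpi/a_v)^{p-1}(u/a_v)^{1-p}$. In the chart $\xi\eta=\tau$ of a node, $u$ is $a_v\xi^j$ times a generator of $L$, for some $j$. Since $a_v\xi^j=a_v\tau^j\eta^{-j}$, condition (3) holds. \qed

\section{Log smooth models}\label{Sec:models}

\subsection{Proof of Theorem~\ref{models}(1)}
Fix a prime $\ell\ge3$ different from $p$. Let $\overline V$ be a log smooth $\cO$-scheme and $V$ its locus of trivial log structure. Then $\overline V$ is log regular, hence normal \cite{Ka2}. We use the following fact.

$(*)$ \emph{A smooth stable pointed curve over $V$, whose Jacobian has constant $\ell$-torsion, extends uniquely to a stable pointed curve over $\overline V$.}

Indeed, it extends over the generic points of the boundary by the stable reduction theorem \cite{DM,Kn} and Raynaud's criterion for semiabelian reduction. Over a log regular base this is sufficient, by \cite[Theorem A]{Mo}. The extension is log smooth over $\overline V$.

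Call a smooth $\QQ$-stack $U$ \emph{good} if the following holds for every finite \'etale cover $U'\to U$. There are $\cO\subset K$, a finite group $\Gamma$, and a $\Gamma$-torsor $V\to U_K$ splitting $U'$, such that $V$ is the locus of trivial log structure of a proper log smooth $\cO$-scheme $\overline V$ to which the action extends. The stack $\cM_{0,3}=\Spec\QQ$ is good. So is $\cM_{1,1}$: take a Galois cover by a hyperbolic curve, and its stable marked model over a large $K$.

Let $U$ be good and let $C\to U$ be a family of hyperbolic curves. We claim that $C$ is good. Let $C'\to C$ be a Galois cover with group $\Gamma'$. By Abhyankar's lemma $C'\to U$ is a family of possibly disconnected hyperbolic curves. Choose $V\to U_K$ splitting the covers formed by their components, their punctures and the $\ell$-torsion of their Jacobians. Then $C'\times_UV\to C_K$ is a $\Gamma'\times\Gamma$-torsor. Fact $(*)$ gives a model of it, equivariant by uniqueness. This proves the claim, so $\cM_{h,n}$ is good for $h\le1$.

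Let $\cH$ be a connected component of $\cH_{G,g,h,n}$. Let $\cH'\to\cH$ be the Galois cover, with group $\Delta$, that orders the marked points of $Y$ and trivializes the $\ell$-torsion of its Jacobian. Its objects have no automorphisms, so $\cH'\to\cM_{h,n}$ is finite \'etale. Choose $V\to\cM_{h,n}\otimes K$ splitting it.

Then $V'=\cH'\times_{\cM_{h,n}}V$ is a disjoint union of copies of components of $V$, and it is a $\Delta\times\Gamma$-torsor over $\cH_K$. Let $\overline V{}'$ be the normalization of $\overline V$ in $V'$. The stack $\cM=[\overline V{}'/(\Delta\times\Gamma)]$ is proper and log smooth over $\cO$. By $(*)$ the curve $Y$ extends to a stable curve over $\cM$. Since $\cM$ is normal and $ST_{G,g,h,n}\to\ocM$ is finite, the stable $G$-torsor extends as well. \qed

\medskip

For part (2) we need a lemma on three-point covers. Put $K_0=W(\overline\FF_p)[1/p]$. The reduction of Fermat quotients used in its proof is classical; see \cite{CM}.

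\begin{lemma}\label{wild}
Let $H=\langle a,b\rangle$ have order $p^2$, where $a$ generates $H$ if $H$ is cyclic. Let $F\to\PP^1$ be an $H$-cover over a finite extension $K/K_0$, with monodromy $a,b,(ab)^{-1}$ at $0,1,\infty$ and unramified elsewhere. Suppose that $F$ has a semistable model over $\cO_K$, and that its points above $0,1,\infty$ are rational. Then $p$ divides $[K:K_0]$.
\end{lemma}

\begin{proof}
The action of $a$ on a tangent line above $0$ shows that $K$ contains a root of unity of the same order as $a$. This settles the cyclic case.

Let $H=(\ZZ/p\ZZ)^2$, and let $\zeta\in K$ be a primitive $p$-th root of unity. By Kummer theory $F$ is given by $y_1^p=c_1x$ and $y_2^p=c_2(1-x)$. The points above $1$ and $0$ are rational, so we may take $c_1=c_2=1$. If $p=2$, evaluating $y_2/y_1$ above $\infty$ gives $\sqrt{-1}\in K$, and we are done.

Let $p$ be odd and $1\le i\le p-2$. The quotient $C$ of $F$ given by $y^p=\phi(x)=x^i(1-x)$ has genus $(p-1)/2$. It has a semistable model over $\cO_K$ by \cite[Appendice]{Ra1}. At $x_0=i/(i+1)$ we have $\phi'(x_0)=0$, and $\phi(x_0)$ and $\phi''(x_0)$ are units. Over $\overline K$ substitute
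$$x=x_0+(\zeta-1)^{p/2}t,\qquad y=\phi(x_0)^{1/p}\big(1+(\zeta-1)w\big).$$
The equation reduces to $w^p-w=ct^2$ with $c\ne0$. This is a smooth curve of genus $(p-1)/2$. So $C$ has potentially good reduction, and hence good reduction over $K$. Moreover the $p$ points above $x_0$ have distinct reductions.

The Galois group of $K$ acts trivially on the special fiber, so it fixes these points. Thus $\phi(x_0)=i^i/(i+1)^{i+1}$ is a $p$-th power in $K$. The product over all $i$ is $(p-1)^{1-p}$, so $1-p$ is a $p$-th power in $K$. If $[K:K_0]$ were prime to $p$, taking norms would make it a $p$-th power in $K_0$. But a $p$-th power in $K_0$ that is $1$ modulo $p$ is $1$ modulo $p^2$.
\end{proof}

\subsection{Proof of Theorem~\ref{models}(2)}
Choose $H=\langle a,b\rangle\subset G$ as in the lemma, and generators $c_1,\dots,c_r$ of $G$. Take the connected $G$-cover of $\PP^1$ with monodromy $(a,b,(ab)^{-1},c_1,c_1^{-1},\dots,c_r,c_r^{-1})$. This fixes $g$ and $n$. Pinch a maximal system of loops, one of which encloses just the first two branch points. The limit is a point $Y_0$ of $ST_{G,g,0,n}(\overline\QQ)$ having the cover $F$ of the lemma as a component. It lies on $d=n-3$ branches $t_1=0,\dots,t_d=0$ of the boundary, and the $t_i$ are local coordinates \cite{ACV}.

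Suppose that $\cM$ is a log smooth model over a tamely ramified $\cO$. Replace $\cO$ by its completed strict henselization, with uniformizer $\varpi$ and fraction field $K$.

{\sc A point of maximal rank.} Take a valuation centered at $Y_0$, trivial on $K$, which gives the $t_i$ rationally independent values. By properness it has a center $m$ on $\cM_K$, lying over $Y_0$. The $t_i$ are invertible on the Hurwitz stack, so they are sections of the log structure at $m$ \cite[Theorem 11.6]{Ka2}. Their classes are independent. So the characteristic monoid at $m$ has rank $d=\dim\cM_K$, and $m$ is a closed point.

{\sc This point is tame.} By properness $m$ extends to the ring of integers of a finite extension of $K$. By \cite[Theorem 3.5]{Ka1} this extension lifts to an \'etale chart $U$ of $\cM$ with a strict \'etale map
$$U\to\Spec\cO[Q]/(q-\varpi).$$
Here $Q$ is a fine monoid of rank $d+1$, and the torsion of $Q^{\rm gp}/\ZZ q$ has order prime to $p$.

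The elements of $Q$ that do not vanish at $m$ form a face $Q'$ of rank one containing $q$. So $Q'^{\rm gp}/\ZZ q$ is finite, of order prime to $p$. The value at $m$ of each element of $Q$ is therefore zero, or a root of order prime to $p$ of a power of $\varpi$. By Hensel's lemma our integral point of $U$ is defined over a tame extension $K'/K_0$.

We obtain a stable marked curve with $G$-action over the strictly henselian ring $\cO_{K'}$, with geometric generic fiber $Y_0$. Its markings and the closures of its generic nodes are sections. Normalizing along the latter gives a semistable model of $F$ on which the points above $0,1,\infty$ are sections. This contradicts Lemma~\ref{wild}. \qed

\section{Examples}\label{Sec:examples}

\subsection{A single group scheme is not enough}
Examples of order $p^2$ in which the reduction is not a torsor are due to Lubin, Romagny and Sa\"{\i}di (see \cite{Ab}) and to Tossici \cite{To}. We record versions that fit inside any group.

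\begin{proposition}\label{nogroup}
Suppose that $G$ is not cyclic of squarefree order. Then some $G$-torsor in characteristic $0$ has a limit in $ST_{G,g,0,n}$ that is not a torsor under any finite flat group scheme extending $G$.
\end{proposition}

\begin{proof}
For some $p$ there is a subgroup $H$ that has order $p^2$, or has order $p$ and is not normal. We choose an $H$-cover of the $x$-line over a large $p$-adic field, with $\val(p)=1$. We mark $0,1,\infty$ and the branch points, so that the Gauss point gives a component of the reduction. We induce to $G$, and make the result connected by gluing it along a free orbit to a connected $G$-cover of another line.

Let $A\subset B$ be the local rings of the $H$-cover at the Gauss point, with residue fields $\kappa=k(x)\subset\kappa'$. Suppose that the limit is a torsor under a model $\cG$ of $G$.

If $|H|=p$, take $y^p=x$. Then $H$ is the subgroup of $G$ that fixes the component and acts trivially on $\kappa'$. So $H$ is the kernel of $G\to\cG(\kappa)$, although it is not normal.

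Let $|H|=p^2$. Then $B$ is a torsor under the closure of $H$. If $\mathfrak A$ is the dual Hopf algebra of this closure, then $B\otimes_A\mathfrak A=\End_AB$. In the examples below $\kappa'/\kappa$ is purely inseparable of degree $p^2$, and $B=A[s]$. For $\sigma\ne1$ write $\sigma s-s=a_\sigma d_\sigma$, with $a_\sigma$ a constant and $d_\sigma\in B^\times$. The operator $(\sigma-1)/a_\sigma$ preserves $B$, so it lies in $\mathfrak A$. It reduces to the derivation $\bar d_\sigma\,\partial/\partial s$. These reductions are proportional over $\kappa'$, hence over $\kappa$. So all ratios $\bar d_\sigma/\bar d_{\sigma'}$ must lie in $\kappa$.

For $H=(\ZZ/p\ZZ)^2$ take $w^p=x$ and $y^p=1-x$. Put $y=(1-w)(1+es)$ with $e^p=p$. Then $\bar s^p$ is the reduction of
$$\frac{1-w^p-(1-w)^p}{p(1-w)^p}.$$
This has a simple zero at $w=0$, so it is not a $p$-th power in $k(w)$. For the two standard generators of $H$, the ratio is a constant times $w/(1-w)$, which is not in $\kappa=k(w^p)$.

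For $H=\ZZ/p^2\ZZ$ take $y^{p^2}=x^p(1+c^px)$ with $1/p<\val(c)<1/(p-1)$. Put $y^p=x(1+cw)$ and $y=w(1+es)$ with $e^p=pc^{1-p}$. Then $\bar w^p=x$. Since $\val(e^p)<\val(c)$, we also get $\bar s^p=\bar w^{1-p}$. Let $\sigma y=\zeta y$ with $\zeta$ of order $p^2$. Then $\sigma^p$ multiplies $1+es$ by $\zeta^p$, and $\sigma$ multiplies it by
$$\zeta\Big(1+\frac{(\zeta^p-1)(1+cw)}{cw}\Big)^{-1}.$$
Since $0<\val((\zeta^p-1)/c)<\val(\zeta-1)$, the ratio is a constant times $1/\bar w$, which is not in $\kappa$.
\end{proof}

In both examples of order $p^2$, Theorem~\ref{main} provides a tower of two torsors. At the Gauss point, the Fermat curve reduces to an $\alpha_p$-torsor over a $\mu_p$-torsor. The cyclic cover reduces to an $\alpha_p$-torsor over an $\alpha_p$-torsor.

\subsection{Stable $p$-torsors that do not lift}\label{notflat}
Let $p$ be odd, let $k$ be algebraically closed of characteristic $p$, and let $z\in k\setminus\{0,1\}$. Let $Y_1$ be the $y$-line. Let $\cX_1$ be its Frobenius twist, with $p$-th roots taken at the images of $0,1,\infty,z$.

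In the charts of Lemma~\ref{local}, the derivation $s\partial_s$ becomes $-w\partial_w$. So the derivations of $Y_1$ over $\cX_1$ are the vector fields vanishing at the four points. As a rational section of this line bundle,
$$\theta=\frac{y(y-1)}{y-z}\,\partial_y$$
has divisor $-2[z]$. It spans a line bundle $L=\cO(-2\Sigma_z)$ on $\cX_1$ whose pullback is the whole sheaf of derivations. Since $\theta^p$ commutes with $\theta$, the bundle $L$ is closed under $p$-th powers. So $Y_1$ is a torsor under a group scheme of height one, with $u=0$.

Let $Y_2$ be the curve $a^p-a=x^2$, over the $x$-line $\cX_2$ twisted at $\infty$. With $\eta^p=1/x$, the function $a'=\eta^2a$ satisfies $a'^p-\eta^{2(p-1)}a'=1$. So $Y_2$ is a torsor with $u=\eta^2$ and $b=0$.

Glue $z$ to $\infty$, with $\xi=sw$ and $\eta=t/w$. On the fiber over the node, both $\xi^2\theta$ and $\partial/\partial a'$ are nonzero multiples of $w^3\partial_w$. So the two torsor structures glue. Marking $0,1,\infty$ on $Y_1$ gives a point of $ST_{p,(p-1)/2,0,3}$.

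On $\cX_1$ we have $b\ne0$, because $\theta$ has a nonzero eigenvalue at $\infty$. By Theorem~\ref{closure}, the torsor lifts if and only if $\theta^p=c\,\theta$ for a constant $c$. The eigenvalues of $\theta$ at $\infty$ and $0$ are $-1$ and $1/z$, so this forces $z\in\FF_p$. Conversely, if $z\in\FF_p$, choose an integer representative of $z$. Then $\theta$ fixes $y^z(y-1)^{1-z}$, so $\theta^p=\theta$.

Thus only the members with $z\in\FF_p$ of this one-parameter family lift to characteristic $0$. In particular $ST_{p,(p-1)/2,0,3}$ has a nonempty generic fiber and is not flat over $\ZZ$.

\end{document}
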